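\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title[Hamilton decompositions above degree $n/3$]{Hamilton decompositions and optimal Hamilton packings in regular graphs of degree above $n/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lambda(G)$ denote the edge-connectivity of $G$. We prove three results for fixed $\alpha>0$ and large $n$.
\begin{itemize}
\item[(i)] [\emph{Decompositions}] A $D$-regular graph $G$ on $n$ vertices with $D\ge(1/3+\alpha)n$ can be decomposed into Hamilton cycles and at most one perfect matching if and only if $\lambda(G)\ge 2\lfloor D/2\rfloor$.
\item[(ii)] [\emph{Packings}] In the same range, the maximum number of edge-disjoint Hamilton cycles in $G$ is exactly $\min\{\lfloor\lambda(G)/2\rfloor,\min_v\lambda(G-v)\}$.
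\item[(iii)] [\emph{Alspach's conjecture for dense graphs}] Every connected Cayley graph of even degree at least $\alpha n$ on an abelian group of order $n$ has a Hamilton decomposition.
\end{itemize}
The constant $1/3$ in (i) and (ii) is best possible. Result (i) extends the theorem of Csaba, K\"uhn, Lo, Osthus and Treglown, which covers $D\ge\lfloor n/2\rfloor$. The proofs rest on a lemma which extends a suitable family of small path systems into an exact Hamilton decomposition.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and results}
A \emph{Hamilton decomposition} of a graph is a partition of its edges into Hamilton cycles. Answering a question of Nash-Williams, Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{III,CKLOT} proved that for large $n$ every $D$-regular graph on $n$ vertices with $D\ge\lfloor n/2\rfloor$ decomposes into Hamilton cycles and at most one perfect matching. Below this degree the graph may be disconnected. More generally, it may have a cut with too few edges to serve all the cycles. Our first result says that nothing else goes wrong until the degree approaches $n/3$. We write $\lambda(G)$ for the edge-connectivity of $G$.

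\begin{thm}\label{decomp}
For every $\alpha>0$ there is an $n_0$ with the following property. Let $G$ be a $D$-regular graph on $n\ge n_0$ vertices, where $D\ge(1/3+\alpha)n$. Then $G$ can be decomposed into Hamilton cycles and at most one perfect matching if and only if $\lambda(G)\ge2\lfloor D/2\rfloor$.
\end{thm}

A set of $s$ vertices, where $1\le s\le D$, sends out at least $s(D+1-s)\ge D$ edges. So $\lambda(G)=D$ whenever $D\ge\lfloor n/2\rfloor$, and Theorem~\ref{decomp} contains the Hamilton decomposition theorem of~\cite{CKLOT}. The constant $1/3$ cannot be lowered.

\begin{prop}\label{sharp}
For every even $D\ge4$ there is a $D$-edge-connected $D$-regular graph on $3D+3$ vertices which has no Hamilton decomposition.
\end{prop}

We do not determine whether the term $\alpha n$ in Theorem~\ref{decomp} can be omitted.

Jackson~\cite{Jackson} showed that every $2$-connected regular graph of degree at least $n/3$ is Hamiltonian. Slightly above this degree, we find the exact size of an optimal packing of Hamilton cycles in every regular graph.

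\begin{thm}\label{pack}
For every $\alpha>0$ there is an $n_0$ with the following property. Let $G$ be a $D$-regular graph on $n\ge n_0$ vertices, where $D\ge(1/3+\alpha)n$. Then the maximum number of edge-disjoint Hamilton cycles in $G$ equals
\[
h(G):=\min\Big\{\lfloor\lambda(G)/2\rfloor,\ \min_{v\in V(G)}\lambda(G-v)\Big\}.
\]
\end{thm}

The method also applies at lower densities. In 1984, Alspach~\cite{Alspach} asked whether every connected Cayley graph of even degree on an abelian group has a Hamilton decomposition. This is known for small degrees and for special group orders and connection sets (see~\cite{BD} for references). The dense case was raised by Bedert, Dragani\'c, M\"uyesser and Pavez-Sign\'e~\cite{BDMP}.

\begin{thm}\label{cayley}
For every $\alpha>0$ there is an $n_0$ such that every connected Cayley graph of even degree at least $\alpha n$ on an abelian group of order $n\ge n_0$ has a Hamilton decomposition.
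\end{thm}

Examples of Bryant and Dean~\cite{BD}, of degree $n/8$, show that the word `abelian' cannot be removed.

The $1$-factorization theorem of~\cite{CKLOT} has already been extended below $n/2$. Chen, Folz and Shan~\cite{CFS} recently showed that small odd cuts are the only obstruction to a $1$-factorization when $D\ge2\lfloor n/10\rfloor$ and $n$ is large. For Hamilton decompositions, the general results below $n/2$ that we know of assume robust expansion. They are due to K\"uhn and Osthus~\cite{KO1,KO2} and, for bipartite graphs, to Granet~\cite{Granet}. We use both.

\subsection{Structure of the argument}
As in~\cite{CKLOT}, the proof of Theorem~\ref{pack} distinguishes three possibilities:
\begin{itemize}
\item[(i)] $G$ consists of two large parts with few edges between them;
\item[(ii)] $G$ is almost bipartite;
\item[(iii)] $G$ is a robust expander.
\end{itemize}
Case (iii) is covered by~\cite{KO2}. In the other two cases we distribute the few `exceptional' edges among small path systems, one for each Hamilton cycle, and then extend these path systems. The second task is carried out by Lemma~\ref{ext}, which also yields Theorem~\ref{cayley}.

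\subsection{The main new ingredient}
In~\cite{III}, exceptional path systems are extended into an approximate decomposition, provided that $G$ is close to two cliques or to a complete bipartite graph. Lemma~\ref{ext} gives an exact decomposition. It allows any bounded number of parts, bipartite or not, of any positive density. It can be viewed as a Hamilton cycle counterpart of the prescribed-palette theorem in~\cite{CFS}, where the same condition on walks is used.

The difficulty is that the theorems of~\cite{KO1,Granet} give no control over which edges end up in the same cycle. We get around this by placing all prescribed edges of the last few cycles on paths which have a common vertex set and common endvertices. These paths are interchangeable, so no control is needed.

Section~\ref{sec:state} contains the statement of Lemma~\ref{ext}. Section~\ref{sec:tools} collects tools, and the lemma is proved in Section~\ref{sec:ext}. We prove Theorems~\ref{decomp} and~\ref{pack} and Proposition~\ref{sharp} in Section~\ref{sec:main}, and Theorem~\ref{cayley} in Section~\ref{sec:cayley}.

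\section{Notation}
Graphs are simple unless they are called multigraphs. We use $|G|$ and $e(G)$ for the numbers of vertices and edges. The number of edges inside $A$ is $e_G(A)$, and $G[A,B]$ is the bipartite graph formed by the $AB$-edges. In a sum $G+H$, multiplicities of edges are added. A \emph{path system} is a forest whose components are paths, possibly trivial. A graph \emph{touches} a vertex if it has an edge at that vertex. A proper edge-colouring is \emph{equitable} if the sizes of its colour classes differ by at most one. A \emph{$\beta$-random} subset contains each element independently with probability $\beta$.

When we say that $H$ has \emph{sides} $X,Y$, we mean that either $X=Y=V(H)$ (the \emph{ordinary case}) or $X,Y$ is a bipartition of $H$ into non-empty sets (the \emph{bipartite case}). A graph $F$ is \emph{balanced} with respect to $X,Y$ if
\[
\sum_{x\in X}(2-d_F(x))=\sum_{y\in Y}(2-d_F(y)).
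\]
This always holds in the ordinary case, and it is unaffected by adding or deleting $XY$-edges.

We write $a\ll b$ if $a$ is positive and sufficiently small in terms of $b$, and $a=b\pm c$ if $|a-b|\le c$. `With high probability' means with probability tending to $1$ as $n\to\infty$.

\section{Statement of the extension lemma}\label{sec:state}
A graph $H$ with sides $X,Y$ is \emph{$c$-linked} if there is an odd $\ell$ with $3\le\ell\le1/c$ such that any $x\in X$ and $y\in Y$, possibly equal, are joined by at least $c|H|^{\ell-1}$ walks of length $\ell$. This implies $\delta(H)\ge c|H|$.

Let $G$ be a $2q$-regular graph on $n$ vertices. A \emph{$c$-framework} in $G$ consists of vertex-disjoint $c$-linked subgraphs $H_1,\dots,H_k$, each with at least $cn$ vertices. Vertices and edges lying in no $H_j$ are \emph{exceptional}, and $Z$ denotes the set of exceptional vertices. An \emph{exceptional decomposition with parameter $\eps$} is a partition of the exceptional edges into path systems $F_1,\dots,F_q$, possibly empty, with the following properties.
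\begin{itemize}
\item[(E1)] Each $F_i$ has at most $\eps n$ edges, and $d_{F_i}(z)=2$ for all $z\in Z$. Each vertex outside $Z$ is touched by at most $\eps n$ of the $F_i$.
\item[(E2)] Each $F_i$ is balanced with respect to the sides of each $H_j$.
\item[(E3)] For each $i$, form a multigraph on $\{1,\dots,k\}$ with one edge or loop $jj'$ for each non-trivial path of $F_i$ whose ends lie in $H_j$ and $H_{j'}$. This multigraph is connected and has even degrees.
\end{itemize}
A graph is \emph{$W$-localized} if all vertices that it touches lie in $W\cup Z$.

\begin{lemma}\label{ext}
Suppose that $1/n\ll\eps\ll\rho\ll\beta\ll c$ and $1/\beta\in\mathbb N$. Let $G$ be a $2q$-regular graph on $n$ vertices with a given $c$-framework. With high probability, a $\beta$-random set $W\subseteq V(G)$ has the following property. Whenever $F_1,\dots,F_q$ is an exceptional decomposition with parameter $\eps$ in which at least $\rho n$ of the $F_i$ are $W$-localized, $G$ has a Hamilton decomposition $C_1,\dots,C_q$ with $F_i\subseteq C_i$ for all $i$.
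\end{lemma}

Note that the $F_i$ may be chosen after $W$ is known.

\section{Useful results}\label{sec:tools}

\subsection{Probabilistic estimates}
We use the Chernoff and Azuma inequalities (see~\cite{JLR}). Suppose that $f$ depends on independent trials and that the $i$th trial affects $f$ by at most $a_i$. Azuma's inequality gives
\[
\mathbb P(|f-\mathbb Ef|\ge x)\le2\exp\Big(-x^2\Big/2\sum_i a_i^2\Big).
\]
For a function of a random permutation of $m$ objects which changes by at most $a$ under transpositions, the same holds with $ma^2$ in place of $\sum a_i^2$.

Fix $x$, $y$ and $\ell\ge3$ in a graph on $n$ vertices. All but $O(n^{\ell-2})$ of the $x$--$y$ walks of length $\ell$ have distinct inner vertices, different from $x$ and $y$. A given inner vertex, or a given edge at $x$ or $y$, lies on $O(n^{\ell-2})$ such walks. Any other edge lies on $O(n^{\ell-3})$ of them. So if we make independent random choices at vertices or edges, the number of surviving walks is within $o(n^{\ell-1})$ of its mean for all $x,y$, with probability $1-o(n^{-2})$. We use this without further comment.

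\begin{prop}\label{second}
Suppose that $1/n\ll\eps\ll\beta,c,1/k$. Consider $m\ge cn$ sets of size at most $k$, with no element lying in more than $\eps n$ of them. With probability at least $0.9$, a $\beta$-random set contains at least $\beta^km/2$ of them.
\end{prop}
\begin{proof}
The number in question has mean at least $\beta^km$ and variance at most $k\eps nm$. Apply Chebyshev's inequality.
\end{proof}

\subsection{Edge-colourings and path systems}
A proper edge-colouring can always be made equitable, with the same number of colours, by exchanging colours along two-coloured paths.

\begin{prop}\label{colour}
Let $\Delta(J)\le q$. Suppose that at most $a$ vertices of $J$ have degree greater than $a$, where $0<2a\le q$. Then $J$ has an equitable $q$-edge-colouring.
\end{prop}
\begin{proof}
Otherwise, by Vizing's theorem, a minimal subgraph which is not $q$-edge-colourable has a vertex $z$ of degree $q$. Some neighbour $y$ of $z$ has degree at most $a$. By Vizing's adjacency lemma (see~\cite{SSTF}), $z$ has at least $q-d(y)+1>a$ neighbours of degree $q$, a contradiction.
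\end{proof}

The next proof blows up Walecki's decomposition, as in~\cite{III}.

\begin{lemma}\label{forests}
Suppose that $1/n\ll\eps\ll c\le1$ and that $s\ge cn$ is an integer. Let $G$ be a graph on $n$ vertices with all degrees $2s\pm\eps n$. Then $G$ contains $s$ edge-disjoint spanning path systems, each with at most $5\eps n/c$ components, which together cover all but at most $5\eps n$ edges at each vertex.
\end{lemma}
\begin{proof}
Take an even $K$ with $1/\eps\le K\le2/\eps$. A random partition gives $K$ classes of size $(1\pm\eps)n/K$ such that each vertex has $(2s\pm2\eps n)/K$ neighbours in each class. By K\"onig's theorem, the graph between any two classes has an equitable colouring with $s':=\lceil(2s+2\eps n)/K\rceil$ colours. Each colour class has at least $(1-4\eps/c)n/K$ edges.

Decompose the complete graph on the $K$ classes into $K/2$ Hamilton paths. The edges of one colour along one of these paths form a path system with at least $n-5\eps n/c$ edges. This gives $Ks'/2$ path systems, and $s\le Ks'/2\le s+3\eps n/2$. Keep $s$ of them. At each vertex, at most $3\eps n$ edges are discarded and at most $2\eps n$ lie inside its class.
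\end{proof}

\subsection{Robust expansion}
A digraph on $n$ vertices is a \emph{robust $(\nu,\tau)$-outexpander} if, for each vertex set $S$ with $\tau n\le|S|\le(1-\tau)n$, at least $|S|+\nu n$ vertices have $\nu n$ or more inneighbours in $S$. \emph{Robust $(\nu,\tau)$-expanders} are the undirected analogue. A bipartite digraph with two classes of size $m$ is a \emph{bipartite robust $(\nu,\tau)$-outexpander} if, for each subset $S$ of either class with $\tau m\le|S|\le(1-\tau)m$, at least $|S|+\nu m$ vertices have $2\nu m$ or more inneighbours in $S$.

\begin{thm}\label{KO}
Suppose that $1/n\ll\nu\ll\tau\ll\eta$. Each of the following has a Hamilton decomposition, provided that it has $n$ vertices and is $r$-regular with $r\ge\eta n$:
\begin{itemize}
\item[(i)] a robust $(\nu,\tau)$-outexpander {\rm\cite{KO1}};
\item[(ii)] a bipartite robust $(\nu,\tau)$-outexpander {\rm\cite{Granet}};
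\item[(iii)] a robust $(\nu,\tau)$-expander, if $r$ is even {\rm\cite{KO2}}.
\end{itemize}
\end{thm}

We also need a consequence of a theorem of K\"uhn, Osthus and Treglown~\cite{KOT}, in the form stated in~\cite[Theorem~4.3]{III}.

\begin{thm}\label{ordered}
Suppose that $1/n\ll\gamma\ll\nu\ll\tau\ll\eta<1$. In a robust $(\nu,\tau)$-outexpander on $n$ vertices with all in- and outdegrees at least $\eta n$, any sequence of at most $\gamma n$ distinct vertices is visited in order by some directed Hamilton cycle.
\end{thm}

\subsection{Linked graphs}
Any two vertices of a $c$-linked graph are joined by a path of length at most $2/c$. Linkedness is also stable under small changes.

\begin{prop}\label{stable}
Let $H$ be $c$-linked with $n$ vertices. If we delete at most $c^2n/4$ vertices, and at most $c^2n/4$ edges at each vertex, the remaining graph is $c/2$-linked.
\end{prop}
\begin{proof}
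Each kind of deletion destroys at most $\ell(c^2n/4)n^{\ell-2}\le cn^{\ell-1}/4$ of the walks between two remaining vertices.
\end{proof}

\begin{lemma}\label{expand}
Suppose that $1/n\ll\eps\ll\nu\ll\tau,c$. Let $H$ be a $c$-linked bipartite graph on $n$ vertices whose sides $X,Y$ differ in size by at most one and whose degrees differ by at most $\eps n$. If $S\subseteq X$ and $\tau n\le|S|\le|X|-\tau n$, then at least $|S|+\nu n$ vertices have $\nu n$ or more neighbours in $S$.
\end{lemma}
\begin{proof}
Let $T$ be the set of these vertices, and suppose that $|T|<|S|+\nu n$. We have $e(S,Y\setminus T)\le\nu n^2$. Comparing the degree sums of $S$ and $T$ gives $e(X\setminus S,T)\le3\nu n^2$. Every walk from $S$ to $Y\setminus T$ uses one of these at most $4\nu n^2$ edges. So there are at most $8\ell\nu n^{\ell+1}$ such walks of length $\ell$. But $|Y\setminus T|\ge\tau n/2$, so there are at least $c\tau^2n^{\ell+1}/2$ of them, a contradiction.
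\end{proof}

The \emph{double cover} of a digraph is the bipartite graph with two copies $x^+,x^-$ of each vertex $x$ and an edge $x^+y^-$ for each edge $xy$. By Lemma~\ref{expand}, a digraph whose double cover is linked and almost regular is a robust outexpander.

\section{Extending path systems into Hamilton decompositions}\label{sec:ext}

\subsection{Sketch proof of Lemma~\ref{ext}}
We treat the graphs $H_j$ one at a time. Following~\cite{III}, we represent paths outside the current graph by `fictive' edges. We extend $r\approx\rho n$ localized path systems into paths with vertex set $W$, all having the same ends $u,v$. We then construct the other $q-r$ Hamilton cycles so that they cover every remaining edge at $W$, except for $r$ edges at each of $u$ and $v$. This resembles the cover-down step of iterative absorption~\cite{BKLO}. Finally, we contract $W$ to one vertex and apply Theorem~\ref{KO}. An auxiliary vertex was used in a similar way in~\cite{GGKO} to obtain decompositions into Hamilton paths.

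\subsection{Closing a path system into a Hamilton cycle}
We cut the given paths at random places and reconnect the pieces. The auxiliary digraph in the proof is of the kind used in~\cite{KO1,III}.

\begin{lemma}\label{close}
Suppose that $1/n\ll\eps\ll\gamma\ll c$. Let $R$ be a $c$-linked graph on $n$ vertices with sides $X,Y$, whose degrees differ by at most $10\gamma n$. Let $L$ be a path system with $V(R)\subseteq V(L)$ and let $E_0\subseteq E(L)$ be a set of $XY$-edges. Suppose that
\begin{itemize}
\item[(i)] $L$ is balanced and has at most $\eps n$ components, all with ends in $V(R)$;
\item[(ii)] all but at most $\eps n$ vertices of $R$ are incident with two edges of $E_0$.
\end{itemize}
Mark each edge of $E_0$ independently with probability $\gamma$. With probability at least $1-n^{-2}$, we can turn $L$ into a cycle on $V(L)$ by deleting some marked edges and adding edges of $R$.
\end{lemma}
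\begin{proof}
Orient each path of $L$. In the bipartite case, direct every path with one end in each side from $Y$ to $X$. Delete the marked edges which are directed from $X$ to $Y$, and call the resulting paths \emph{segments}. Let $X_0$ and $Y_0$ be the sets of tails and heads of the deleted edges. By (ii), with probability at least $1-n^{-2}$ the following hold for all $x\in X$ and $y\in Y$:
\begin{itemize}
\item $|X_0|=|Y_0|=\gamma|X|\pm2\eps n$;
\item in $R$, the vertex $x$ has $\gamma d_R(x)\pm2\eps n$ neighbours in $Y_0$, and $y$ has $\gamma d_R(y)\pm2\eps n$ neighbours in $X_0$;
\item $R$ has at least $c(\gamma n)^{\ell-1}/2$ walks of length $\ell$ from $x$ to $y$ whose inner vertices lie alternately in $Y_0$ and $X_0$.
\end{itemize}

In the bipartite case, all but at most $\eps n$ segments run from $Y$ to $X$. The others have both ends in $X$ or both ends in $Y$. Since $L$ is balanced, there are equally many of each kind, and we pair them up. Replace each pair $P=x\dots x'$, $P'=y\dots y'$ by two \emph{virtual} segments, from $y$ to $x$ and from $y'$ to $x'$.

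In both cases all segments now start in $Y$ and end in $X$. Define a digraph $Q$ on the segments by joining one to another if $R$ has an edge from the end of the first to the start of the second. Then $|Q|=\gamma|X|\pm3\eps n$, and $|X|\ge cn$. If we allow loops, the double cover of $Q$ is $c3^{-1/c}$-linked. Its degrees are at least $c|Q|/2$ and differ by at most $11\gamma^2n$. Removing the loops has a negligible effect.

Choose $\gamma\ll\nu\ll\tau\ll c$. By Lemma~\ref{expand} and Theorem~\ref{ordered}, $Q$ has a Hamilton cycle which visits the virtual segments pair by pair. For a given pair, the corresponding route goes from $y$ to $x$, then along a path $S$ to $y'$, and then to $x'$. We replace this by $P'$ from $y$ to $y'$, then $S$ backwards, and then $P$ from $x$ to $x'$. Doing so for all pairs gives the required cycle.
\end{proof}

\subsection{Decomposing a single linked graph}

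\begin{lemma}\label{single}
Suppose that $1/n\ll\eps\ll\rho\ll\beta\ll c$ and $1/\beta,q\in\mathbb N$. Let $H$ be a $c$-linked graph on $n$ vertices with sides $X,Y$. With high probability, a $\beta$-random set $W\subseteq V(H)$ has the following property. Let $F_1,\dots,F_q$ be balanced path systems on $V(H)$ such that
\begin{itemize}
\item[(i)] the multigraph $H+F_1+\dots+F_q$ is $2q$-regular;
\item[(ii)] $e(F_i)\le\eps n$ for all $i$, and each vertex is touched by at most $\eps n$ of the $F_i$;
\item[(iii)] $F_1,\dots,F_r$ touch only vertices of $W$, where $r:=\lfloor\rho n\rfloor$.
\end{itemize}
Then $H+F_1+\dots+F_q$ has a Hamilton decomposition $C_1,\dots,C_q$ with $F_i\subseteq C_i$ for all $i$.
\end{lemma}
\begin{proof}
We call the edges of $H$ \emph{real} and those of the $F_i$ \emph{fictive}. We may assume that all degrees in $H$ lie between $2q-2\eps n$ and $2q$, so $q\ge cn/2$. Choose $\eps\ll\gamma\ll\rho\ll\gamma'\ll\beta$. Constants implied by $O(\cdot)$ may depend on $\rho,\beta,c$, and $a\approx b$ means $|a-b|=O(\eps n)$.

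Let $t:=1/\beta-1$. Assign each vertex outside $W$ at random to one of $T_1,\dots,T_t$. With high probability, each of the classes $W,T_1,\dots,T_t$ has the following properties, where $c_1>0$ depends only on $\beta$ and $c$.
\begin{itemize}
\item[(a$_1$)] It contains $\approx2\beta q$ neighbours of every vertex, $\approx\beta|X|$ vertices of $X$ and $\approx\beta|Y|$ vertices of $Y$.
\item[(a$_2$)] For all $x\in X$ and $y\in Y$, it contains the inner vertices of at least $c_1n^{\ell-1}$ walks of length $\ell$ from $x$ to $y$.
\end{itemize}
We show that these properties suffice. Let the $F_i$ be given. As they are balanced, $|X|=|Y|\pm\eps n$. Move $O(\eps n)$ further vertices into $W$, including two vertices $u,v\in X$, and let $U:=V(H)\setminus W$. In the bipartite case we do this so that $|U\cap Y|=|U\cap X|+1$. After halving $c_1$, properties (a$_1$) and (a$_2$) still hold.

\step{Step 1: Interchangeable paths.}
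For $i=1,\dots,r$ we construct edge-disjoint $u$--$v$ paths $P_i$ with vertex set $W$, each consisting of $F_i$ and real edges. Add a temporary fictive edge $uv$ to $F_i$. The result $F_i'$ is a path system, and it is balanced with respect to $X\cap W,Y\cap W$ by our choice of $U$.

The unused part of $H[W]$ has degrees $2\beta q\pm3\rho n$, and is $c_1/2$-linked by Proposition~\ref{stable}. By Lemma~\ref{forests} it has a spanning path system with at most $\sqrt\rho\,n$ components. Delete the edges of this system at vertices touched by $F_i'$, and add $F_i'$. Apply Lemma~\ref{close} with $\rho^{1/3},\gamma'$ in place of $\eps,\gamma$. Here $R$ is the unused part of $H[W]$, and $E_0$ consists of the real edges of the path system. We obtain a cycle on $W$ containing $F'_i$. Removing $uv$ gives $P_i$.

Next choose a set $E_u$ of $r$ real edges from $u$ to $U$ and a set $E_v$ of $r$ real edges from $v$ to $U$. We require that their $2r$ ends in $U$ are distinct, and that each set is spread as evenly as possible over $T_1,\dots,T_t$. Together, $E_u$, $E_v$ and the $P_i$ contain exactly $2r$ edges at each vertex of $W$.

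\step{Step 2: A reserve graph.}
Let $p:=r/(\beta qt)$, so that $p<1/t$. Form $R$ by keeping each edge of $H[U]$ with probability $p$. With high probability the following holds, where $c_2>0$ depends only on $\rho,\beta,c$.
\begin{itemize}
\item[(a$_3$)] In $R$, each vertex of $U$ has $\approx2p\beta q$ neighbours in each $T_j$. For each $j$, any $x\in X\cap U$ and $y\in Y\cap U$ are joined in $R$ by at least $c_2n^{\ell-1}$ walks of length $\ell$ with inner vertices in $T_j$.
\end{itemize}
Let $H'$ consist of the real edges outside $R$, $E_u$, $E_v$ and the $P_i$. We split $H'$ into spanning subgraphs $G_1,\dots,G_t$ as follows, with all random choices independent.
\begin{itemize}
\item An edge between $W$ and $T_j$ goes to $G_j$.
\item An edge inside $W$ goes to a uniformly random $G_j$.
\item An edge between $T_a$ and $T_b$, where $a\ne b$, goes to a uniformly random $G_j$ with $j\ne a,b$.
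\item An edge inside $T_a$ goes to $G_a$ with probability $(1/t-p)/(1-p)$, and otherwise to a uniformly random $G_j$ with $j\neq a$.
\end{itemize}
A vertex of $W\cup T_j$ has expected degree $\approx2\beta q(1+1/t-p)=2(q-r)/t$ in $G_j$. A vertex of $T_a$ has degree $\approx2(q-r)$ in $H'$, and its expected degrees in the $G_j$ with $j\ne a$ agree up to $O(\eps n)$. So we can fix an outcome which satisfies (a$_3$) and the following.
\begin{itemize}
\item[(a$_4$)] All degrees in $G_j$ are $\approx2(q-r)/t$, and no edge of $G_j$ joins $W\cup T_j$ to $U\setminus T_j$.
\end{itemize}

\step{Step 3: An approximate decomposition.}
Apply Lemma~\ref{forests} to each $G_j$ so as to obtain $q-r$ spanning path systems in total. Each has $O(\eps n)$ components, and together they miss $O(\eps n)$ edges of $H'$ at each vertex. Label them $L_{r+1},\dots,L_q$ in a uniformly random order. From each $L_i$ delete the edges at vertices touched by $F_i$, and then add $F_i$.

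By (ii), a given edge is deleted with probability at most $2\eps n/(q-r)$. A transposition of the labels changes the number of deleted edges at a vertex by at most $4$. So by Azuma's inequality we may assume that each vertex loses $O(\eps n)$ edges. Each $L_i$ still has $O(\eps n)$ components. We say that the edges of $L_i$ have \emph{colour} $i$, and that the remaining edges of $H'$ are \emph{uncoloured}.

\step{Step 4: Covering the edges at $W$.}
We colour all uncoloured edges which meet $W$ by means of two operations. Both keep each $L_i$ a path system, and neither affects the fictive edges. Note that each $w\in W$ has degree exactly $2(q-r)$ in $H'+F_{r+1}+\dots+F_q$.

First consider in turn each uncoloured edge $ww'$ inside $W$. Choose a colour $j$ in which each of $w,w'$ has two real edges to $U$. Uncolour these four edges and give $ww'$ colour $j$. We \emph{charge} this operation to $j$ and to the ends in $U$ of the four edges. Each vertex of $W$ has $O(\eps n)$ uncoloured edges throughout, and $|W|\le2\beta n$. So there are at least $q/2$ choices for $j$.

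Then consider in turn each uncoloured edge $wx$ with $w\in W$ and $x\in U$. There is a colour $i$ with $d_{L_i}(w)<2$. Call a coloured edge \emph{fixed} if it is fictive or meets $W$. Choose a real edge $wy$ with $y\in U$, of colour $j$ say, such that $x$ lies on no fixed edge of colour $j$ and $y$ lies on no fixed edge of colour $i$. Each of these two conditions excludes at most $2|W|+4\eps n$ edges, so there are at least $q/2$ choices. Uncolour the edges of colour $j$ at $x$ and those of colour $i$ at $y$. Then give $wx$ colour $j$ and $wy$ colour $i$. Now $x$ is a leaf of $L_j$ and $y$ is a leaf of $L_i$, so no cycle arises. We charge this operation to $j$, to $y$, and to the other ends of the at most four edges that were uncoloured at $x$ and $y$.

There are $O(\eps n^2)$ operations in all. So at any time only $O(\sqrt\eps n)$ colours and vertices have been charged $\sqrt\eps n$ times. In a single operation, a given colour or vertex would be charged by at most five of the available choices. Hence we can always avoid charging these colours and vertices again.

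It follows that each vertex plays the role of $x$ only $O(\sqrt\eps n)$ times. The same holds for each colour in the role of $i$. Indeed, $\sum_{w\in W}(2-d_{L_i}(w))=O(\sqrt\eps n)$ after the operations of the first kind. This sum never increases afterwards, and it drops whenever the colour plays the role of $i$. Thus we finish with the following property.
\begin{itemize}
\item[(a$_5$)] Each vertex of $W$ has degree two in every $L_i$. Each $L_i$ differs in $O(\sqrt\eps n)$ edges from the path system given by Lemma~\ref{forests}. Each $x\in U$ satisfies $\sum_i(2-d_{L_i}(x))=O(\sqrt\eps n)$.
\end{itemize}

\step{Step 5: The cycles $C_{r+1},\dots,C_q$.}
We close the $L_i$ in turn, using unused edges of $R$. Suppose that $L_i$ came from $G_j$. Let $U_i$ consist of $U\setminus T_j$ and the ends of the paths in $L_i$. By (a$_5$), $U_i\subseteq U$. Let $E_0$ be the set of real edges of $L_i$ inside $U\setminus T_j$. By (a$_4$) and (a$_5$), all but $O(\sqrt\eps n)$ vertices of $U_i$ lie on two edges of $E_0$. Moreover, $L_i$ consists of $F_i$ and $XY$-edges, so it is balanced with respect to $X\cap U_i,Y\cap U_i$.

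Suppose that at most $3\gamma n$ edges of $R$ have been used at each vertex so far. By (a$_3$) and Proposition~\ref{stable}, the unused part of $R[U_i]$ is $c_2/2$-linked, and its degrees differ by at most $4\gamma n\le10\gamma|U_i|$. Apply Lemma~\ref{close} with $\eps^{1/3}$ in place of $\eps$. With probability at least $1-4/n^2$ it turns $L_i$ into a Hamilton cycle $C_i$, which contains $F_i$ and all edges of $L_i$ that meet $W$.

Each real edge is considered for marking at most once. So with high probability at most $2\gamma n$ edges are ever marked at any vertex. By (a$_5$), at most $2\gamma n+O(\sqrt\eps n)\le3\gamma n$ edges of $R$ are then used at any vertex. Hence with high probability all of $C_{r+1},\dots,C_q$ can be constructed.

\step{Step 6: The cycles $C_1,\dots,C_r$.}
The remaining multigraph is $2r$-regular. It consists of the $P_i$, the sets $E_u,E_v$, and a graph $H^*\subseteq H[U]$. This graph contains the unused part of $R$, so it is $c_2/2$-linked. Delete the $P_i$ and replace $W$ by a single vertex $b$, incident with the edges of $E_u\cup E_v$. This gives a simple $2r$-regular graph. In the bipartite case it has classes $(U\cap X)\cup\{b\}$ and $U\cap Y$, which have equal size. We now orient it.

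Direct $E_u$ towards $b$ and $E_v$ away from $b$. Give each edge of $H^*$ one of its two directions or no direction, each with probability $1/3$. We can fix an outcome with the following properties, where $c_3>0$ depends only on $c_2$ and $c$.
\begin{itemize}
\item In- and outdegrees differ by at most $n^{2/3}$ at each vertex.
\item The undirected edges form a $c_3$-linked graph on $U$.
\item In the ordinary case, the double cover of the directed part of $H^*$ is $c_3$-linked. In the bipartite case, the edges of $H^*$ directed from $X$ to $Y$ form a $c_3$-linked graph, and so do those directed from $Y$ to $X$.
\end{itemize}
While some vertex has excess indegree, take a path of at most $4/c_3$ undirected edges from it to a vertex of excess outdegree, and direct this path. At most $n^{5/3}$ paths are needed. So only $O(n^{5/6})$ vertices ever lie on $n^{5/6}$ of them, and we avoid such vertices as inner vertices. Then $O(n^{5/6})$ edges are used at each vertex, and Proposition~\ref{stable} shows that the next path always exists. Afterwards the undirected edges have even degrees, and we give them an Eulerian orientation.

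The resulting digraph is $r$-regular. Choose $1/n\ll\nu\ll\tau\ll c_3,\rho$. By Lemma~\ref{expand}, the digraph is a robust $(\nu,\tau)$-outexpander or a bipartite robust $(\nu,\tau)$-outexpander, since the single vertex $b$ has a negligible effect. Theorem~\ref{KO} decomposes it into $r$ Hamilton cycles. Each uses one edge of $E_u$ and one edge of $E_v$. Replacing $b$ by $P_i$ in the $i$th cycle gives $C_i$.
\end{proof}

\subsection{Combining the parts}

\begin{proof}[Proof of Lemma~\ref{ext}]
Write $V_j:=V(H_j)$. With high probability each $W\cap V_j$ has the property in Lemma~\ref{single}, with $\eps/c$ in place of $\eps$. If $k=1$, suppress the vertices of $Z$ in each $F_i$, apply this property, and put the vertices back.

Let $k\ge2$. The multigraph in (E3) has an Euler tour. Following it, we join the paths of $F_i$ into one cycle $Q_i$ by \emph{temporary} edges. Each temporary edge lies inside some $V_j$, and each $V_j$ contains at least one.

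Now treat $j=1,\dots,k$ in turn. For each $i$, delete the temporary edges of $Q_i$ inside $V_j$. This leaves disjoint paths with ends in $V_j$. Suppressing their vertices outside $V_j$ gives a path system $F_i^*$, in which every vertex of $V_j$ has the same degree as in $F_i$. So Lemma~\ref{single} decomposes $H_j+F_1^*+\dots+F_q^*$ into Hamilton cycles on $V_j$, the $i$th of which contains $F_i^*$. Restore the suppressed vertices and take the resulting cycle as the new $Q_i$. It covers $V_j$ and retains all edges of the old $Q_i$ except the temporary edges inside $V_j$. After $k$ rounds the $Q_i$ form the required decomposition.
\end{proof}

\section{Finding exceptional decompositions above degree $n/3$}\label{sec:main}
We may assume that $\alpha$ is small. Throughout this section,
\[
1/n\ll\nu\ll\tau\ll\eps\ll\rho\ll\beta\ll\alpha,\qquad 1/\beta\in\mathbb N.
\]

\subsection{The three cases}
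The following lemma adapts the trichotomy used in~\cite{CKLOT}. A more general structure theorem appears in~\cite{KLOS}.

\begin{lemma}\label{three}
Let $G$ be $D$-regular on $n$ vertices with $D\ge(1/3+\alpha)n$. Then one of the following holds:
\begin{itemize}
\item[(i)] $V(G)$ has a partition $A,B$ with $|A|,|B|\ge n/4$ and $e(A,B)\le\eps^3n^2$;
\item[(ii)] $V(G)$ has a partition $A,B$ with $e(A)+e(B)\le\eps^3n^2$;
\item[(iii)] $G$ is a robust $(\nu,\tau)$-expander.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that $S$ witnesses the failure of (iii). Let $T$ be the set of vertices with at least $\nu n$ neighbours in $S$. At most $\nu n^2$ adjacent pairs $(x,y)$ have $x\in S$ and $y\notin T$. Since $G$ is regular and $|T|<|S|+\nu n$, at most $2\nu n^2$ have $x\notin S$ and $y\in T$. So all but $3\nu n^2$ edges lie inside $P:=S\cap T$, inside $Q:=V(G)\setminus(S\cup T)$, or between $S\setminus T$ and $T\setminus S$.

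Call one of these four sets \emph{large} if it has at least $\sqrt\nu n$ vertices. A large set contains a vertex meeting at most $6\sqrt\nu n$ of the other edges. Hence $S\setminus T$ is large if and only if $T\setminus S$ is, and every large set has at least $D-6\sqrt\nu n>n/3$ vertices. If $S\setminus T$ and $T\setminus S$ are large, then $P$ and $Q$ are not, and (ii) holds. Otherwise $P$ and $Q$ are both large, since neither has more than $(1-\tau)n$ vertices. Then (i) holds with $A=P$.
\end{proof}

\subsection{Localized edge-colourings}

\begin{lemma}\label{local}
Let $J$ be a graph on $n$ vertices with $\Delta(J)\le q$, where $n/10\le q\le n$. Suppose that $|Z|\le\eps n$ and that all vertices outside $Z$ have degree at most $\eps n$. Let $s:=\lfloor e(J)/q+1/2\rfloor$ and let $W$ be $\beta$-random. With probability at least $0.9$, $J$ has an equitable $q$-edge-colouring with at least $2\rho n$ classes that are $W$-localized and have size $s$.
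\end{lemma}
\begin{proof}
Fix an equitable $q$-edge-colouring, using Proposition~\ref{colour}. At least $q/2$ classes have size $s$. Select each of these independently with probability $100\rho$. With high probability the number selected lies between $4\rho n$ and $200\rho n$.

Group the edges not inside $Z$ into \emph{bundles}. For each $z\in Z$, the edges from $z$ to $V(J)\setminus Z$ form a bundle, and the edges avoiding $Z$ form one more. For a bundle of size $m$, let $\xi$ be the number of its edges inside $W\cup Z$ minus the number of its edges in selected classes. Call the bundle \emph{bad} if $\xi<0$. We have $\mathbb E\xi\ge\beta^2m/2$. The variance of $\xi$ is at most $2m$ for a bundle at $z$. For the last bundle it is at most $(2\eps n+s)m\le25\eps nm$. By Chebyshev's inequality, the expected total size of the bad bundles is at most $(8|Z|+100\eps n)/\beta^4$. So with probability at least $0.95$ this total is at most $\rho n$.

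Deselect every class which meets a bad bundle. Let $J'$ be the union of the $r\ge2\rho n$ classes still selected. In each bundle, replace the edges of $J'$ by equally many edges of that bundle inside $W\cup Z$. This gives a $W$-localized graph $J''$ with $rs$ edges and with the same degrees as $J'$ on $Z$. Hence $\Delta(J'')\le r$ and $\Delta(J-J'')\le q-r$. By Proposition~\ref{colour}, we can colour $J''$ equitably with $r$ colours and $J-J''$ equitably with $q-r$ colours. The class sizes are the same as in the original colouring.
\end{proof}

\subsection{Covering the exceptional vertices}\label{sec:cover}
In this subsection $G$ is $2q$-regular with $2q\ge(1/3+\alpha/2)n$, and $A,B$ is a partition of $V(G)$. In the \emph{two parts case} we assume $|A|,|B|\ge n/4$ and put $J:=G[A,B]$. In the \emph{almost bipartite case} we put $J:=G[A]+G[B]$. In both cases we assume that
\[
\Delta(J)\le q\quad\text{and}\quad e(J)\le\eps^3n^2.
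\]
Let $Z$ be the set of vertices with $d_J(v)\ge\eps n$, and let $J_Z:=G[Z]-J$. Then
\begin{equation}\label{Z}
|Z|\le2e(J)/(\eps n)\le2\eps^2n\quad\text{and}\quad e_G(Z)\le|Z|^2/2\le2\eps\,e(J).
\end{equation}
A decomposition of $J+J_Z$ into path systems $F_1,\dots,F_q$ is \emph{$W$-suitable} if
\begin{itemize}
\item[(S1)] each $F_i$ has at most $\eps n$ edges, and at least $\rho n$ of them are $W$-localized;
\item[(S2)] in the two parts case, each $F_i$ has an even number of $AB$-edges, one of which is a component of $F_i$;
\item[(S3)] in the almost bipartite case, $e_{F_i}(A)-e_{F_i}(B)=|A|-|B|$ for all $i$.
\end{itemize}

\begin{lemma}\label{cover}
With high probability, a $\beta$-random set $W$ is such that every $W$-suitable decomposition extends to a Hamilton decomposition of $G$.
\end{lemma}
\begin{proof}
In the two parts case let $H_1:=G[A\setminus Z]$ and $H_2:=G[B\setminus Z]$. Here $|A|,|B|\ge2q-\eps n$, so $|A|,|B|\le n-2q+\eps n$. In the almost bipartite case let $H_1:=G[A\setminus Z,B\setminus Z]$. Here regularity gives
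\begin{equation}\label{diff}
e(A)-e(B)=q(|A|-|B|),
\end{equation}
so $|A|,|B|\le n/2+\eps n$. In both cases $\delta(H_j)\ge2q-2\eps n>n/3$, and any two vertices in the same side of $H_j$ have at least $\alpha n$ common neighbours. Thus we have an $\alpha/3$-framework, with $\ell=3$.

The exceptional edges outside $J+J_Z$ all join $Z$ to $V(G)\setminus Z$. Each $z\in Z$ has at least $q-|Z|$ of them, and with high probability at least $\beta q/2$ of these end in $W$. Given a $W$-suitable decomposition, say that $z$ has $2-d_{F_i}(z)$ \emph{slots} in $F_i$. The total number of slots of $z$ equals the number of its remaining edges. For each $z$ in turn we assign these edges to the slots. We only add $zy$ to $F_i$ if $F_i$ does not yet touch $y$, so the $F_i$ remain path systems.

Throughout, each $F_i$ touches at most $3\eps n$ vertices, and each vertex outside $Z$ is touched by at most $2\eps n$ systems. So we can first fill the slots in $\lceil\rho n\rceil$ fixed localized systems greedily, using edges to $W$. At least $q/2$ slots remain. Each is incompatible with at most $3\eps n$ edges, and each edge is incompatible with at most $4\eps n$ slots. Hall's theorem completes the assignment.

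We obtain an exceptional decomposition with parameter $2\eps$. Indeed, the added edges are not in $J$, so (S2) gives (E3) and (S3) gives (E2). The other condition is trivial in each case. Now apply Lemma~\ref{ext}.
\end{proof}

\subsection{The almost bipartite case}

\begin{lemma}\label{bip}
In the almost bipartite case of Section~\ref{sec:cover}, $G$ has a Hamilton decomposition.
\end{lemma}
\begin{proof}
Choose $W$ satisfying Lemma~\ref{cover}, and satisfying Lemma~\ref{local} for both $G[A]$ and $G[B]$. By~\eqref{diff}, the class sizes for $G[A]$ are those for $G[B]$ shifted by $|A|-|B|$, and the same holds for the value $s$ in Lemma~\ref{local}. So we can pair the classes of the two colourings to form $q$ matchings satisfying (S3), of which at least $2\rho n$ are $W$-localized.

Add each edge of $J_Z$ in turn to a class in which neither of its ends has a neighbour in $Z$. This is possible since $q>2|Z|$. The new edge then lies in a path of length at most three, so no cycle arises. Each class gains at most $|Z|$ edges, and the decomposition is $W$-suitable.
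\end{proof}

\subsection{The two parts case}

\begin{lemma}\label{two}
Let $G$ be as in Lemma~\ref{three}, and suppose that (i) holds. Then $G$ contains $h(G)$ edge-disjoint Hamilton cycles.
\end{lemma}
\begin{proof}
Let $q:=\lfloor D/2\rfloor$. Choose $A,B$ as in (i) with $e(A,B)$ minimal, and put $J:=G[A,B]$. Then $|A|,|B|\ge n/3$, so moving one or two vertices cannot reduce $e(J)$. In particular $\Delta(J)\le q$. Let
\[
h:=\min\{q,\lfloor e(J)/2\rfloor,e(J)-\Delta(J)\}\ge h(G).
\]
By the max-flow min-cut theorem, a largest subgraph of $J$ with maximum degree at most $h$ has $\min_{S\subseteq V(G)}(h|S|+e(J-S))\ge2h$ edges. Colouring $2h$ of these equitably gives edge-disjoint matchings $M_1,\dots,M_h$ of size two.

Call an edge $uv$ inside $A$ or $B$ an \emph{obstruction} if $J$ consists of two stars with $q$ edges each, centred at $u$ and $v$.

\step{Step 1: Making the degree even.}
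If $D$ is even there is no obstruction, since moving $u$ and $v$ would give a cut with $2q-2$ edges.

If $D$ is odd, then $e(J)\equiv|A|\equiv|B|\pmod2$. We delete a perfect matching, chosen as follows. If $e(J)$ is odd, first take an edge of $J$ outside $M_1,\dots,M_h$. If the remaining graph has an obstruction $uv$, take $uv$ too. It is disjoint from the first edge because $\Delta(J)\le q$. Next match the remaining vertices with $d_J\ge\eps n$ greedily within their own parts. What is left of each part has even order less than $2n/3$ and minimum degree more than $n/3$, so it has a perfect matching by Dirac's theorem.

The matchings $M_i$ survive, so the value of $h$ for the new graph is no smaller. We may therefore assume that $G$ is $2q$-regular and has no obstruction. In particular $e(J)$ is even.

\step{Step 2: Decomposing $J$ into matchings.}
If $e(J)\ge2q$, choose $W$ satisfying Lemmas~\ref{local} and~\ref{cover}, and take the colouring given by Lemma~\ref{local}.

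Suppose that $e(J)<2q$. Take $M_1,\dots,M_h$ as classes, and make each further edge of $J$ a class of its own. This gives $e(J)-h=\max\{e(J)/2,\Delta(J)\}\le q$ classes. Add empty classes to make $q$ in total. We fill all classes up to matchings of size two by repeatedly replacing edges $aa'$ in $A$ and $bb'$ in $B$ by \emph{new} edges $ab,a'b'$. Each time we use four vertices of current $J$-degree at most $100$ which are not touched by the receiving classes, and for which $ab,a'b'$ are non-edges. This is possible because at most $q/25$ vertices have larger $J$-degree. The modified graph is $2q$-regular, with $e(J)=2q$ and $\Delta(J)\le q$. It has no obstruction, as the ends of a new edge have small $J$-degree. Apply Proposition~\ref{second} to the vertex sets of the classes with $Z$ removed. This gives a set $W$ satisfying Lemma~\ref{cover} for which at least $2\rho n$ classes are $W$-localized.

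In either case $J$ is now decomposed into $q$ matchings of size $s$ or $s+1$, where $s\ge2$. It suffices to turn these into a $W$-suitable decomposition. If new edges were added, no edge of $J$ will change its class below, so the Hamilton cycles containing $M_1,\dots,M_h$ will lie in the original graph.

\step{Step 3: Correcting parities.}
Pair up the classes of odd size, pairing localized classes with each other as far as possible. In each pair move one edge from one class to the other. The receiving class is a path system. It had at least three edges, so one of its components is still a single edge. Call all other classes \emph{clean}. There are at least $q/2$ clean classes, and each is a matching of even size at least $\max\{2,s-1\}$. At least $\rho n$ classes are still localized.

\step{Step 4: Adding $J_Z$.}
Each edge $uv$ of $J_Z$ lies inside $A$ or $B$. A clean class is \emph{safe} for $uv$ unless it has size two and touches both $u$ and $v$. Call $uv$ \emph{critical} if it has fewer than $q/10$ safe classes.

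There is at most one critical edge. Otherwise at least $q/4$ clean classes of size two would each touch three vertices of $Z$, and so contain an edge inside $Z$. But then $s\le3$, and~\eqref{Z} gives $e_G(Z)\le8\eps q$, a contradiction.

Suppose that a critical edge $uv$ has no safe class. As $uv$ is not an obstruction, some class is not clean. Its partner from Step 3 touches $u$. Redo the move in this pair, transferring the edge at $u$ instead. The partner is now safe for $uv$, and every other edge has lost at most one safe class.

Add the critical edge, if there is one, to a safe class. Then add each other edge of $J_Z$ to a safe class which has so far received fewer than $\lceil s/8\rceil$ edges of $J_Z$, and in which neither of its ends has a neighbour in $Z$. By~\eqref{Z}, these two conditions exclude at most $32\eps q+2|Z|<q/10-1$ classes. As in Lemma~\ref{bip}, no cycle arises.

A clean class of size at least four has more than $2\lceil s/8\rceil$ edges of $J$, so one of them remains a component. A clean class of size two receives at most one edge, for which it is safe, so the same holds. Hence the decomposition is $W$-suitable.
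\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{pack}]
A Hamilton cycle uses at least two edges of every cut of $G$ and at least one edge of every cut of $G-v$. So $h(G)$ is an upper bound.

For the lower bound, by Lemma~\ref{two} we may assume that Lemma~\ref{three}(i) fails. Then every cut has at least $D$ edges. If $D$ is odd, Tutte's theorem therefore gives a perfect matching $M$. If $D$ is even, let $M$ be empty. As $h(G)\le\lfloor D/2\rfloor$, it suffices to find a Hamilton decomposition of $G-M$. If Lemma~\ref{three}(iii) holds, then $G-M$ is a robust $(\nu/2,\tau)$-expander and Theorem~\ref{KO}(iii) applies. Otherwise choose $A,B$ minimizing $e_G(A)+e_G(B)$. Every vertex then has at most $\lfloor D/2\rfloor$ neighbours in its own class, and Lemma~\ref{bip} applies to $G-M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decomp}]
Necessity is clear. Let $q:=\lfloor D/2\rfloor$ and suppose that $\lambda(G)\ge2q$. Let $S,S'$ be non-empty sets partitioning $V(G)\setminus\{v\}$. Adding the sizes of the cuts around $S$ and $S'$ gives $2e(S,S')+D\ge4q$, so $e(S,S')\ge q$. Thus $h(G)=q$. Removing $q$ edge-disjoint Hamilton cycles leaves either no edges or a perfect matching.
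\end{proof}

Our example replaces vertices of a multigraph by cliques, as Bryant and Dean do in~\cite{BD}.

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $D=2q$. Take vertices $a_i,v_i$ for $i\in\mathbb Z_3$. Join $v_i$ to $a_i$, $a_{i+1}$ and $a_{i-1}$ by $q$, $1$ and $q-1$ edges respectively. Any three vertices span at most $2q-1$ edges. Now replace $v_1a_2$ and one copy of $v_2a_1$ by $v_1v_2$ and $a_1a_2$, and call the resulting $2q$-regular multigraph $Q$. In $Q$, any two vertices span at most $q$ edges and any three span at most $2q$. So $Q$ is $2q$-edge-connected.

In a Hamilton decomposition of $Q$, each of the $q$ cycles would contain a copy of $a_1v_1$ and a copy of $a_2v_2$. By counting degrees, the cycle containing $v_1v_2$ would also contain $a_1a_2$. It would therefore contain a $4$-cycle, which is impossible.

Replace each $a_i$ by a copy of $K_D$, attaching one of the $D$ edges at $a_i$ to each vertex of the clique. This gives a simple $D$-regular graph on $3D+3$ vertices. A cut which splits a clique has at least $D-1$ edges, and hence at least $D$, as all cuts are even. The other cuts come from $Q$. In a Hamilton decomposition of this graph, each cycle would use exactly two of the $D$ edges leaving each clique. Contracting the cliques would give a Hamilton decomposition of $Q$.
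\end{proof}

\section{The Cayley graph case}\label{sec:cayley}
Let $\Gamma$ be an abelian group of order $n$, and let $S=-S$ be a generating set with $0\notin S$ and $|S|=2q\ge\alpha n$. Let $G$ be the corresponding Cayley graph.

\subsection{Finding a framework}
We use a standard Fourier argument to find a coset which contains most of $S$. Take $L>\log_2(2/\alpha)+1$ and $1/n\ll\delta_0\ll\delta_1\ll\dots\ll\delta_L\ll\alpha$. At the start of round $j\ge1$ we have a coset $a+N$ of a subgroup $N$ such that $T:=S\cap(a+N)$ satisfies $|S\setminus T|\le\sqrt{\delta_{j-1}}\,n$. Initially $N=\Gamma$. We stop if
\begin{equation}\label{fourier}
\Big|\sum_{s\in T}\chi(s)\Big|\le(1-\delta_j)|T|\quad\text{for every character $\chi$ which is non-trivial on $N$.}
\end{equation}

Suppose that $\chi$ violates~\eqref{fourier}. Then $\sum_{s\in T}|\chi(s)-\omega|^2\le2\delta_jn$ for some $\omega$ with $|\omega|=1$. So $\chi$ maps all but $32\delta_jn/\alpha^2$ elements of $T$ into an arc of length $\alpha$. On $a+N$, the character takes $g\ge2$ equally spaced values, each at most $n/g$ times. If the arc contained two of these values, it would contain at most $\alpha g/\pi$ of them. They would account for at most $\alpha n/\pi$ elements, which is too few. Hence one coset of $N\cap\ker\chi$ contains all but $\sqrt{\delta_j}\,n$ elements of $S$, and we use it in the next round.

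Each round at least halves $|N|$, while $|N|\ge|T|\ge q\ge\alpha n/2$. So we stop in some round $j\le L$. Put $\eps:=\sqrt{\delta_{j-1}}$. Since $|T|>|S|/2$, the sets $T$ and $-T$ meet. Thus $2a\in N$ and $T=-T$.

Choose an odd $\ell\ge3$ with $(1-\delta_j)^{\ell-2}\le\alpha/4$, and let $y-x\in a+N$. By~\eqref{fourier} and Parseval's identity, the number of $x$--$y$ walks of length $\ell$ with steps in $T$ is
\[
\frac1n\sum_\chi\Big(\sum_{s\in T}\chi(s)\Big)^{\ell}\,\overline{\chi(y-x)}\ \ge\ \frac{|T|^\ell}{|N|}-(1-\delta_j)^{\ell-2}|T|^{\ell-1}\ \ge\ \frac\alpha4|T|^{\ell-1}.
\]
So the components of the Cayley graph of $T$ form a $c$-framework with $Z=\emptyset$, where $c$ depends only on $\delta_j$ and $\alpha$. If $a\in N$, each component is ordinary and spans a coset of $N$. Otherwise each is bipartite, with two cosets as its sides. Every vertex meets at most $\eps n$ exceptional edges. We may choose $\rho,\beta$ with $\eps\ll\rho\ll\beta\ll c$ and $1/\beta\in\mathbb N$.

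\subsection{Constructing the exceptional decomposition}

\begin{proof}[Proof of Theorem~\ref{cayley}]
Constants implied by $O(\cdot)$ now depend only on $\alpha$. Let $m:=|N|\ge q$. If $m=n$ there are no exceptional edges, and Lemma~\ref{ext} applies with empty path systems. Otherwise contract each coset of $N$, keeping loops and parallel edges. This gives a $2qm$-regular multigraph $Q$ on at most $2/\alpha$ vertices.

We claim that $Q$ has $q$ edge-disjoint Hamilton cycles. If $|Q|\ge3$, its underlying simple graph is a connected abelian Cayley graph and so is Hamiltonian~\cite{CQ}. Each of its edges has multiplicity at least $m\ge q$. If $|Q|=2$, the two vertices are joined by $m|S\setminus N|$ edges. This is at least $2q$, since $|S\setminus N|=1$ forces $m\ge2q$. The claim follows.

Give these Hamilton cycles the colours $1,\dots,q$. By Petersen's theorem, the rest of $Q$ decomposes into $2$-factors. Discard those without exceptional edges. The others fall into $O(1)$ types, where two $2$-factors have the same type if they agree up to parallel edges. Distribute each type as evenly as possible among the colours $i>q/2$. Let $F_i\subseteq G$ consist of the exceptional edges of colour $i$.

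Then $e(F_i)=O(\eps n)$ for all $i$, and $e(F_i)\le|Q|$ for $i\le q/2$. The exceptional edges of any $2$-factor of $Q$ have an even number of ends in each component of the framework. They also have equally many ends in its two sides. The edges taken from a Hamilton cycle of $Q$ connect all components. So (E2) and (E3) hold as soon as every $F_i$ is a matching.

To achieve this, permute the colours within the parallel classes of $Q$ so as to minimize the number of adjacent pairs of exceptional edges of $G$ with the same colour. Suppose that an edge $e$ of colour $i$ lies in such a pair. Its parallel class $P$ consists of exceptional edges. It forms a $d$-regular graph on one or two cosets for some $d\ge1$, so $md/2\le|P|\le md$. Since each type was distributed evenly, each colour occurs $O(d)$ times in $P$.

Only $O(\eps nd)$ edges of $P$ meet an edge of $F_i$. At most $2\eps n$ of the systems touch an end of $e$, and their colours also account for only $O(\eps nd)$ edges of $P$. So some $e'\in P$ is of neither kind. Exchanging the colours of $e$ and $e'$ reduces the number of adjacent pairs with the same colour, a contradiction.

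Thus $F_1,\dots,F_q$ is an exceptional decomposition with parameter $O(\eps)$. Apply Proposition~\ref{second} to the sets of vertices touched by the $F_i$ with $i\le q/2$. With probability at least $0.9$, at least $\rho n$ of the $F_i$ are $W$-localized. Lemma~\ref{ext} now gives a Hamilton decomposition of $G$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alspach} B.~Alspach, Research Problem 59, \emph{Discrete Math.} 50 (1984), 115.
\bibitem{BKLO} B.~Barber, D.~K\"uhn, A.~Lo and D.~Osthus, Edge-decompositions of graphs with high minimum degree, \emph{Adv. Math.} 288 (2016), 337--385.
\bibitem{BDMP} B.~Bedert, N.~Dragani\'c, A.~M\"uyesser and M.~Pavez-Sign\'e, The Lov\'asz conjecture holds for moderately dense Cayley graphs, arXiv:2603.08675.
\bibitem{BD} D.~Bryant and M.~Dean, Vertex-transitive graphs that have no Hamilton decomposition, \emph{J. Combin. Theory Ser. B} 114 (2015), 237--246.
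\bibitem{CQ} C.~C.~Chen and N.~F.~Quimpo, On strongly Hamiltonian abelian group graphs, in \emph{Combinatorial Mathematics VIII}, Lecture Notes in Math. 884, Springer, 1981, 23--34.
\bibitem{CFS} G.~Chen, F.~Folz and S.~Shan, A sharp form of the Overfull Conjecture, arXiv:2611.32763.
\bibitem{III} B.~Csaba, D.~K\"uhn, A.~Lo, D.~Osthus and A.~Treglown, Proof of the $1$-factorization and Hamilton decomposition conjectures III: approximate decompositions, arXiv preprint, 2014.
\bibitem{CKLOT} B.~Csaba, D.~K\"uhn, A.~Lo, D.~Osthus and A.~Treglown, Proof of the $1$-factorization and Hamilton decomposition conjectures, \emph{Mem. Amer. Math. Soc.} 244 (2016), no.~1154.
\bibitem{GGKO} A.~Gir\~ao, B.~Granet, D.~K\"uhn and D.~Osthus, Path decompositions of tournaments, \emph{Proc. London Math. Soc.} 126 (2023), 429--517.
\bibitem{Granet} B.~Granet, Hamilton decompositions of regular bipartite tournaments, arXiv:2209.02988.
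\bibitem{Jackson} B.~Jackson, Hamilton cycles in regular $2$-connected graphs, \emph{J. Combin. Theory Ser. B} 29 (1980), 27--46.
\bibitem{JLR} S.~Janson, T.~\L uczak and A.~Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.
\bibitem{KLOS} D.~K\"uhn, A.~Lo, D.~Osthus and K.~Staden, The robust component structure of dense regular graphs and applications, \emph{Proc. London Math. Soc.} 110 (2015), 19--56.
\bibitem{KO1} D.~K\"uhn and D.~Osthus, Hamilton decompositions of regular expanders: a proof of Kelly's conjecture for large tournaments, \emph{Adv. Math.} 237 (2013), 62--146.
\bibitem{KO2} D.~K\"uhn and D.~Osthus, Hamilton decompositions of regular expanders: applications, \emph{J. Combin. Theory Ser. B} 104 (2014), 1--27.
\bibitem{KOT} D.~K\"uhn, D.~Osthus and A.~Treglown, Hamiltonian degree sequences in digraphs, \emph{J. Combin. Theory Ser. B} 100 (2010), 367--380.
\bibitem{SSTF} M.~Stiebitz, D.~Scheide, B.~Toft and L.~M.~Favrholdt, \emph{Graph Edge Coloring}, Wiley, 2012.
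\end{thebibliography}

\end{document}
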